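# The Hammel–Yorke–Grebogi shadowing law for logistic maps and Hénon attractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hammel, Yorke and Grebogi conjectured that a typical orbit with noise $d$ of a typical chaotic dissipative map stays within $\sqrt d$ of a true orbit for a time of order $1/\sqrt d$. We prove this law, with these exponents and no logarithmic loss, for almost every logistic map and for the Hénon attractors at the Benedicks–Carleson parameters. For these attractors we also prove that the time scale is sharp, and that the law fails if it is required of every pseudo-orbit. The main tool is a general theorem that carries true orbits to noisy ones by a nearly volume-preserving change of the initial point.

## 1. Introduction

A *$d$-pseudo-orbit* of $f:\mathbb R^m\to\mathbb R^m$ is a sequence
$$y_k=f(y_{k-1})+\xi_k,\qquad |\xi_k|\le d,\qquad 1\le k\le N. \tag{1}$$
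It is *$r$-shadowed* if some true orbit $x_k=f^k(x_0)$ satisfies $|x_k-y_k|\le r$ for $0\le k\le N$.

Hammel, Yorke and Grebogi [HYG1, HYG2] verified by computer that particular pseudo-orbits of the logistic and Hénon maps are shadowed for a long time. They conjectured that, typically, accuracy $\sqrt d$ is achieved for $N\approx1/\sqrt d$.

**Previous results.**

- The finite-time shadowing theorems of Sauer–Yorke [SY] and Chow–Palmer [CP] give conditions that can be checked on a given pseudo-orbit. They do not say how often these conditions hold.
- Tikhomirov [T1] introduced the property $\mathrm{FinHolSh}(\theta,\omega)$: every $d$-pseudo-orbit of length $\sim d^{-\omega}$ is $O(d^\theta)$-shadowed. For $C^2$ diffeomorphisms he proved that it implies structural stability when $\theta>1/2$ and $\theta+\omega>1$. He stated the conjecture as $\mathrm{FinHolSh}(1/2,1/2)$.
- Infinite random pseudo-orbits can be almost surely unshadowable [YY, T3].
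- Polynomial shadowing times for random pseudo-orbits were proved for linear skew products over uniformly hyperbolic bases by Tikhomirov [T2] and Monakov–Tikhomirov [MT]. The latter note that no general statement of Hammel–Yorke–Grebogi type is known.
- Hénon attractors are stochastically stable [BV2]. This concerns stationary measures rather than individual orbits.

**New results.** We treat the two families in which the law was observed.

- **(Q)** $f(x)=1-ax^2$ with $0<a<2$, which is the logistic family after an affine change of variable. Here $B$ is the interior of the interval of points with bounded orbit.
- **(H)** $f(X,Y)=(1-aX^2+Y,\,bX)$, with $(a,b)$ in the Benedicks–Carleson set, which has positive Lebesgue measure (see §4). Here $B$ is the basin of the strange attractor.

**Theorem A.** *Let $f$ be as in (H), or as in (Q) with $a$ outside a set of measure zero. Let $\nu$ be an absolutely continuous probability measure on $B$, and let $\varepsilon>0$. There are $C,t,d_0>0$ with the following property.*

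*For every $d<d_0$, every $1\le N\le t/\sqrt d$ and every sequence $|\xi_k|\le d$, there is a set of initial points $y_0$ of $\nu$-measure at least $1-\varepsilon$ for which the pseudo-orbit (1) has a true orbit $(x_k)$ with*
$$\Big(\sum_{k=0}^N|x_k-y_k|^2\Big)^{1/2}\le CNd\le\sqrt d .$$

By Fubini's theorem this covers every random noise that is bounded by $d$ and independent of $y_0$. No density, centering or independence in time is needed.

**Theorem B.** *Let $f$ be as in (H). Let $y_0$ have law $\nu$, and let the $\xi_k$ be uniform in the disc of radius $d$, all independent. For each $t>0$ there is $p_0>0$ such that, for all small $d$ and all $N\ge t/\sqrt d$, the pseudo-orbit fails to be $d^{1/4}$-shadowed with probability at least $p_0$.*

*Moreover, for all small $d$ some $d$-pseudo-orbit of length $O(\log(1/d))$ is not $d^{1/4}$-shadowed.*

Thus, for these attractors, as $d\to0$,
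$$\mathbb P\big(y_0,\dots,y_N\text{ is }\sqrt d\text{-shadowed}\big)\to1\quad\Longleftrightarrow\quad N\sqrt d\to0 .$$
The last part of Theorem B shows that $\mathrm{FinHolSh}(1/2,1/2)$ fails on a parameter set of positive measure. So the conjecture has to be read as a statement about typical pseudo-orbits.

The method also gives polynomial shadowing times in every dimension under a moment condition (Corollary 4).

We do not treat all dissipative plane maps, nor Hénon's original parameters, where even the existence of a strange attractor is open. We also do not prove that the shadowing probability tends to $0$ when $N\sqrt d\to\infty$.

## 2. From true orbits to noisy orbits

Let $f:\mathbb R^m\to\mathbb R^m$ be $C^2$ with $\|D^2f\|\le M$. Write $\|v\|_2=(\sum|v_k|^2)^{1/2}$ and $\|g\|_\infty=\max|g_k|$. Along the orbit $x_k=f^k(x)$ consider
$$v_k=Df(x_{k-1})v_{k-1}+g_k,\qquad 1\le k\le N. \tag{2}$$
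Let $S_N(x)$ be the least number such that (2) has a solution with $\|v\|_2\le S_N(x)$ whenever $\|g\|_\infty\le1$. This is the quantity $Q$ of [T1], with the solution measured in $\ell^2$ instead of $\ell^\infty$.

**Theorem C.** *Fix $N$ and $\xi$ with $\|\xi\|_\infty\le d$. On the open set $\{x: 8MdS_N(x)^2<1\}$ there is an injective $C^1$ map $h$ such that the pseudo-orbit (1) with $y_0=h(x)$ satisfies*
$$\|(y_k-x_k)\|_2\le2dS_N(x),\qquad |\log\det Dh(x)|\le4mMdS_N(x)^2 .$$

The proof uses the least-squares correction familiar from numerical work [FS, W]. The key point is the Jacobian bound. Because of it, we only need statistical information about the unperturbed map.

*Proof.* Define $F:(\mathbb R^m)^{N+1}\to(\mathbb R^m)^N$ by $F(y)_k=y_k-f(y_{k-1})$. Its derivative $L$ is onto. Put
$$G=L^*(LL^*)^{-1},\qquad P=I-GL,\qquad S(y)=\max_{\|g\|_\infty\le1}\|G(y)g\|_2 .$$
Here $P$ is an orthogonal projection of rank $m$, and $Gg$ is the solution of $Lv=g$ of least norm. So $S=S_N(x)$ at the orbit of $x$.

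Clearly $\|G\|\le S$. Averaging $\|Gg\|_2^2$ over vectors $g$ with independent entries $\pm m^{-1/2}$ gives the Hilbert–Schmidt bound $\|G\|_{HS}\le\sqrt m\,S$.

Let a prime denote differentiation in a direction $e$. Then $\|L'\|\le M\|e\|_2$, and
$$G'=-GL'G+PL'^*G^*G. \tag{3}$$

Follow the $C^1$ vector field $V=G\xi$, starting from the orbit of $x$. Since $\|V\|_2\le dS$, formula (3) shows that the locally Lipschitz function $S$ satisfies $|\dot S|\le2MdS^3$. Hence $S^{-2}$ changes at rate at most $4Md$. The solution therefore exists up to time $1$, with $S^2\le2S_N(x)^2$, and moves a distance at most $2dS_N(x)$. Since $LV=\xi$, it ends at a point $y$ with $F(y)=\xi$. Set $h(x)=y_0$. The flow is injective and $y$ is determined by $y_0$, so $h$ is injective.

The divergence of $V$ is the trace of $e\mapsto G'\xi$. We bound the two terms of (3).

- The map $e\mapsto L'V$ has blocks $-D^2f(y_k)(\cdot,V_k)$, so its Hilbert–Schmidt norm is at most $\sqrt m\,M\|V\|_2$. The first term thus has trace at most $mMdS^2$ in absolute value.
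- The second term has rank at most $m$ and norm at most $MdS^2$.

So $|\operatorname{div}V|\le4mMdS_N(x)^2$ along the solution.

Finally, $y\mapsto(y_0,F(y))$ is a volume-preserving diffeomorphism. In these coordinates the time-one map translates the second variable by $\xi$. Its Jacobian at $(x,0)$ is therefore $\det Dh(x)$, and Liouville's formula completes the proof. ∎

We record a consequence of the change of variables formula. Let $\nu$ have density $\varphi$. Let $h$ be injective on a Borel set $A$ and piecewise $C^1$, with Jacobian in $[e^{-\theta},e^\theta]$, $\theta\le m$, and $|h(x)-x|\le r$. Then
$$\nu(h(A))\ge e^{-\theta}\nu(A)-o(1)\qquad(r\to0), \tag{4}$$
uniformly in $A$ and $h$. Indeed, $\int_A|\varphi\circ h-\varphi|\to0$ uniformly. This is clear for continuous compactly supported $\varphi$, and the Jacobian bound extends it to $L^1$.

**Corollary 1.** *Suppose that the variables $S_N/a_N$ are tight under an absolutely continuous probability $\nu$. Then the conclusion of Theorem A holds whenever $a_N\le t/\sqrt d$, with the bound $Ca_Nd\le\sqrt d$.*

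*Proof.* Choose $C$ so that $A=\{S_N\le Ca_N/2\}$ has measure at least $1-\varepsilon/2$ for every $N$. Take $t$ small, and apply Theorem C and (4). ∎

So Theorem A follows if $S_N/N$ is tight. We use two elementary lemmas.

**Lemma 2.** *Let $\rho_n$ be nonnegative functions on a measure space with $|\{\rho_n\le r\}|\le Kr$ for all $n$ and $r$. Put $R_N=(\sum_{n<N}\rho_n^{-2})^{1/2}$. Then $|\{R_N>s\}|\le2KN/s$.*

*Proof.* We have $\int\min(\rho_n^{-2},s^2)\le2Ks$. Hence $\int\min(R_N^2,s^2)\le2KNs$. Apply Markov's inequality. ∎

**Lemma 3.** *Let $f$ be a diffeomorphism, and let $|f^kx-f^kz|\to0$ exponentially. Suppose that for each $N$ equation (2) along the orbit of $z$ has a solution, linear in $g$, with*
$$\|v\|_2\le R_N\|g\|_\infty,\qquad |v_k|\le C(1+k)^q\|g\|_\infty ,$$
*where $R_N\ge1$ and $C,q$ do not depend on $N$. Then $\sup_NS_N(x)/R_N<\infty$.*

*Proof.* Choose $k_0$ so that $C(1+k)^q\|Df(x_k)-Df(z_k)\|\le1/2$ for $k\ge k_0$. A Neumann series in $\ell^\infty$ solves the equation with matrices $Df(z_k)$ for $k<k_0$ and $Df(x_k)$ for $k\ge k_0$, with $\|v\|_2\le2R_N\|g\|_\infty$. Redefine $v_k$ for $k<k_0$ by solving backwards along the orbit of $x$. This costs a factor independent of $N$. ∎

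Here is a first application. Let $f$ be a diffeomorphism. Let $\mu$ be a compactly supported invariant probability with an invariant splitting $E^s\oplus E^u$ and projections $P^s,P^u$. For a fixed $\lambda<1$ put
$$\Gamma(z)=\sup_{n\ge0}\lambda^{-n}\max\big(\|Df^nP^s(z)\|,\ \|Df^{-n}P^u(z)\|\big).$$
Suppose that $\int\Gamma^s\,d\mu<\infty$ for some $s>0$. Since $\Gamma$ changes by a bounded factor at each step, this holds if the entrance time to some set $\{\Gamma\le\text{const}\}$ has an exponential tail. By Borel–Cantelli, the set $Z$ of points with $\Gamma(f^kz)=O(k^{1/s})$ has full measure.

**Corollary 4.** *If an absolutely continuous probability $\nu$ is carried by the stable manifolds of points of $Z$, then $\sqrt d$-shadowing holds as in Theorem A for $N\le t\,d^{-s/(s+2)}$.*

*Proof.* For $z\in Z$, the solution
$$v_k=\sum_{j\le k}Df^{k-j}P^sg_j-\sum_{j>k}Df^{k-j}P^ug_j$$
is $O((1+k)^{1/s})$. Apply Lemma 3, and then Corollary 1 with $a_N=N^{1/s+1/2}$. ∎

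## 3. Proof of Theorem A for the quadratic family

From now on $K$ denotes constants that may depend on $f$ and may change from line to line.

By [L] and [AM], almost every parameter is of one of two types.

In the first, almost every point of $B$ converges to a hyperbolic attracting cycle. Solving (2) forwards from $v_0=0$ gives $S_N(x)\le C(x)\sqrt N$, and Corollary 1 applies.

In the second, all cycles are repelling, and $c_j=f^j(0)$ satisfies, for some $\lambda>1$,
$$D_j:=|Df^{j-1}(c_1)|\ge K^{-1}\lambda^j,\qquad |c_j|\ge K^{-1}j^{-2}.$$
Since $\sum D_j^{-1/2}<\infty$, the theorem of Nowicki and van Strien [NS] gives $|f^{-n}A|\le K|A|^{1/2}$ for all $n$ and all measurable $A\subset B$. Taking $A=[1-ar^2,1]$ yields
$$|\{x\in B:|f^nx|\le r\}|\le Kr. \tag{5}$$

We next show, by the binding argument of [BC], that for some $\lambda_1>1$
$$|Df^n(x)|\ge K^{-1}\lambda_1^n\min_{k<n}|f^kx|. \tag{6}$$

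*Bound periods.* Let $\delta$ be small and $0<|x|\le\delta$. Let $p=p(x)$ be the first $j\ge1$ with $|f^jx-c_j|>|c_j|/(10j^2)$. Summability of $j^{-2}$ gives bounded distortion. So for $1\le j\le p$,
$$|Df^j(x)|\asymp|x|D_j,\qquad |f^jx-c_j|\asymp x^2D_j .$$
It follows that
$$p\le K\log(1/|x|),\qquad |f^px-c_p|\ge K^{-1}p^{-4},\qquad |Df^p(x)|\ge K^{-1}p^{-2}\lambda^{p/2}.$$
These constants do not depend on $\delta$, and $p\to\infty$ as $x\to0$.

*First entries.* Suppose that the orbit of $x$ first enters $(-\delta,\delta)$ at time $n$. Let $T$ be the component of $f^{-n}(-2\delta,2\delta)$ containing $x$. We claim that $0\notin f^kT$ for $k<n$.

Otherwise, by symmetry, $f^{n-k}[0,\delta]\subset(-2\delta,2\delta)$. The bound on $|c_{n-k}|$ then gives $n-k\ge K^{-1}\delta^{-1/2}>p(\delta)$. By (5), $|f^{p(\delta)}[0,\delta]|\le K\delta$. For small $\delta$ this contradicts the lower bound $K^{-1}p(\delta)^{-4}$.

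So $f^n$ maps $T$ diffeomorphically onto $(-2\delta,2\delta)$. By (5), $|T|\le K\delta$. The Koebe principle [MS] gives $|Df^n(x)|\ge\kappa_0$, with $\kappa_0>0$ independent of $\delta$.

*Conclusion.* Fix $\delta$ so small that each complete bound period expands by at least $(2/\kappa_0)\lambda^{p/3}$. By Mañé's theorem [MS], $n$ steps outside $(-\delta,\delta)$ expand by at least $C_\delta\lambda_\delta^n$, where $\lambda_\delta>1$. Together with the bound $\kappa_0$, this shows that a first entry at time $n$ expands by at least $(\kappa_0/2)\lambda_1^n$, for some $\lambda_1\in(1,\min(\lambda_\delta,\lambda^{1/3}))$. Multiply these estimates along the orbit. Only a final, incomplete bound period contributes a factor $|f^kx|$. This proves (6).

Now solve (2) backwards from $v_N=0$. By (6),
$$|v_k|\le\sum_{j=k+1}^N|Df^{j-k}(x_k)|^{-1}\le K\sum_{i=k}^{N-1}\lambda_1^{-(i-k)}|x_i|^{-1}.$$
Young's convolution inequality gives $S_N(x)\le K(\sum_{i<N}x_i^{-2})^{1/2}$. By (5) and Lemma 2, $S_N/N$ is tight. ∎

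## 4. Known facts about Hénon attractors

The parameter set of [BC] is constructed with constants $1\gg\delta\gg2-a\gg b>0$, which we take sufficiently small in this order. Let $W$ be the unstable manifold of the fixed point in the first quadrant, and let $\tau$ be its unit tangent. The attractor is $\overline W$. Near it $\|Df\|\le5$, and $\det Df=-b$. The *strip* is $\{|X|<\delta\}$.

We use the following results of [BC, BY1, BY2, BV1]. The construction is summarized in [ACF, §3]. Below, $c\in(0,1)$ is an absolute constant and $\kappa=c/100$.

**(H1) Free and bound times.** Orbits in $W$ are divided into free and bound times. A free point $z$ in the strip is a *free return*. It has a binding critical point $\zeta\in W$, at distance $\rho=|z-\zeta|$, and a bound period $p$ with
$$\tfrac13\log(1/\rho)\le p\le5\log(1/\rho).$$
Its next free iterate is $f^pz$. The image of any other free point is free.

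Free segments of $W$ are graphs of slope at most $2b/\delta$, with slope and curvature $O(b)$ in the strip. A free segment has a single binding point. If the segment crosses the strip, it contains that point, at abscissa $O(b)$.

**(H2) Expansion.** If $z$ and $f^nz$ are free, then $|Df^n(z)\tau|\ge\delta e^{cn}$. At a free return,
$$|Df^p(z)\tau|\ge e^{cp},\qquad |Df^{-j}(z)\tau|\le e^{-cj}\quad(j\ge0).$$

**(H3) Bound periods.** At a free return put $w_j=Df^j(z)(0,1)$ and $W_j=|w_j|$. Then
$$W_j\ge K^{-1}e^{cj},\qquad W_j\ge K^{-1}e^{-\kappa j}W_k\qquad(0\le k\le j\le p). \tag{7}$$
Let $e$ be the unit vector most contracted by $Df^p(z)$. The angle between $e$ and $\tau$ lies between $\rho$ and $10\rho$ ("correct splitting").

At a critical point, (7) holds for all $j$. There we put $e=\tau$, and $|Df^je|\le(C_0b)^j$ with $C_0$ independent of $b$.

In the sources, the second inequality of (7) is expressed through the vectors $w_j^*$ of the splitting algorithm. Along a critical orbit these lose at most the smallest return distance, which is at least $e^{-\alpha_0j}$ for a tiny constant $\alpha_0$. They are comparable along bound orbits, and $|w_j|/|w_j^*|=e^{O(\alpha_0j)}$. See [BC, §7], and also [MV, §§9–10] and [WY, §4].

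**(H4) Partitions and distortion.** Let $\gamma\subset W$ be a short free arc around the fixed point, so that $W=\bigcup_{j\ge0}f^j\gamma$. There are increasing partitions $\mathcal P_n$ of $\gamma$ into arcs, up to a countable set, with $\mathcal P_0=\{\gamma\}$.

An element $\omega\in\mathcal P_n$ is subdivided only if $f^n\omega$ is free and meets the strip. It is then cut along the following grid. On each side of the binding point, the range $(e^{-\mu-1},e^{-\mu}]$ of horizontal distances is divided into $\mu^2$ equal intervals, said to have *depth* $\mu$. Short end pieces are attached to their neighbours, and a piece straddling an edge of the strip is assigned to one side of it.

Each resulting piece is either an *outside* piece, of which there is at most one on each side of the strip, or has a depth $\mu$ and lies in three adjacent grid intervals. If a cut occurs, every piece is at least as long as a grid interval of its depth (the outermost depth, for an outside piece).

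The points of $\omega\in\mathcal P_n$ have the same free times up to $n$. At each free return before $n$, their distances $\rho$ agree up to a factor $K$. If $f^n\omega$ is free, then $|Df^n\tau|$ varies on $\omega$ by at most a factor $K$.

**(H5) The basin** [BV1]. Lebesgue-almost every $x\in B$ lies on the stable curve of a point $\pi(x)\in W$, so that $|f^kx-f^k\pi(x)|\to0$ exponentially. The projection $\pi$ is absolutely continuous: preimages of sets of zero length have zero area.

## 5. Proof of Theorem A for Hénon attractors

For $z\in\gamma$ put $z_n=f^nz$. Let $\rho_n(z)$ be the distance $\rho$ at $z_n$ if $z_n$ is a free return, and $1$ otherwise. Define $R_N$ as in Lemma 2, so that $R_N^2\ge N$. We write $|\cdot|$ for arclength.

### Frequency of close returns

For $\omega\in\mathcal P_n$ with $f^n\omega$ free, put $D_n(\omega)=\inf_\omega|Df^n\tau|$. Let $Z_n=\sum1/D_n(\omega)$, summed over these elements.

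**Lemma 5.** *We have $\sup_n Z_n<\infty$. Consequently $|\{\rho_n\le r\}|\le Kr$, and the elements of $\mathcal P_n$ whose image is free and shorter than $\ell$ have total length at most $K\ell$.*

*Proof.* The term $\omega=\gamma$, if present, is at most $1/\delta$. Any other $\omega$ was cut from a parent $\omega^+\in\mathcal P_k$ at a last time $k<n$. Fix a large $\mu_0$.

If the piece was outside or had depth at most $\mu_0$, then $|f^n\omega|$ is bounded below, by (H2). Distortion gives $1/D_n(\omega)\le K|\omega|/|f^n\omega|$. So these terms sum to at most a constant $K(\mu_0)$.

Each parent has at most $2\mu^2$ pieces of depth $\mu$. For these, $n-k\ge\mu/4$ and $D_n(\omega)\ge\delta e^{c(n-k)}D_k(\omega^+)$. Therefore
$$Z_n\le K(\mu_0)+\Big(\delta^{-1}\sum_{\mu>\mu_0}2\mu^2\sum_{i\ge\mu/4}e^{-ci}\Big)\max_{k<n}Z_k .$$
For large $\mu_0$ the bracket is at most $1/2$, which proves the first claim.

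For $r<1$, the part of a free segment where $\rho\le r$ has length at most $3r$. So $|\{\rho_n\le r\}|\le3rZ_n$. The last claim follows from $|\omega|\le|f^n\omega|/D_n(\omega)$. ∎

### One bound period

In the notation of (H3), put $e_j=Df^j(z)e$. For $j\le p$ at a free return, and for all $j\ge0$ at a critical point,
$$|e_j|\le Kb^je^{2\kappa j}/W_j. \tag{8}$$
To see this, write $e_j=\beta_jw_j+n_j$ with $n_j\perp w_j$. The determinant gives $|n_j|\le b^j/W_j$. Hence $|\beta_{j+1}-\beta_j|\le5b^j/(W_jW_{j+1})$. At a free return $|\beta_p|\le b^p/W_p^2$, and at a critical point $\beta_j\to0$. Summing backwards and using (7) gives $|\beta_j|\le Kb^je^{2\kappa j}/W_j^2$, which proves (8).

**Lemma 6.** *Let $z$ be a free return, and let $|g_j|\le2$ for $0\le j\le p$. Equation (2) along $z,\dots,f^pz$ has a solution $u$, linear in $g$, such that $u_0-g_0$ is parallel to $\tau$ and*
$$\sum_{k=0}^p|u_k|\le K/\rho,\qquad |u_p|\le Ke^{3\kappa p}.$$
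*Moreover, $t_k=Df^k(z)\tau$ satisfies $|t_k|\le Ke^{\kappa p}|t_p|$ for $k\le p$.*

*Proof.* By (H3),
$$|t_k|\le2|e_k|+K\rho W_k,\qquad |\det(t_k,e_k)|\ge\rho b^k/2 .$$
Also $|t_p|\ge\max(1,\rho W_p/2)$. With (7) and (8), this gives the last assertion.

Write $g_j=\alpha_jt_j+\beta_je_j$ and set
$$u_k=\Big(\sum_{j\le k}\beta_j\Big)e_k-\Big(\sum_{j>k}\alpha_j\Big)t_k .$$
This solves (2), and $u_0-g_0$ is parallel to $\tau$. For $k\le j$, (7) and (8) give
$$H(k,j):=\frac{|t_k||e_j|}{\rho b^j}\le K\rho^{-1}b^ke^{-cj/2}+Ke^{3\kappa j}.$$
The contribution of $g_j$ to $u_k$ is at most $KH(k,j)$ if $j>k$, and at most $Kb^{k-j}H(j,k)$ if $j\le k$. Thus
$$\sum|u_k|\le K/\rho+Kp^2e^{3\kappa p},\qquad |u_p|\le Kb^p/\rho+Ke^{3\kappa p}.$$
By (H1), $b^p\le\rho$ and $p^2e^{4\kappa p}\le K/\rho$. ∎

### A whole orbit

**Lemma 7.** *For almost every $z\in\gamma$ and every $N$, equation (2) along the orbit of $z$ has a solution, linear in $g$, with*
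$$\|v\|_2\le KR_N(z)\|g\|_\infty,\qquad |v_k|\le C(z)(1+k)^2\|g\|_\infty .$$

*Proof.* Assume $\|g\|_\infty\le1$. Extend $g$ by zero up to the first free time $N'\ge N$. Write $A_k=Df(z_k)$ and $\tau_k=\tau(z_k)$.

*Step 1: a solution with tangential errors.* Start with $\tilde u_0=0$. At a free time $k$, let $\tilde u_k^\perp$ be the component of $\tilde u_k$ normal to $\tau_k$.

- If $k<N'$ is a free return, apply Lemma 6 with $\tilde u_k^\perp$ in place of $g_0$. This defines $u_k,\dots,u_{k+p-1}$. Call the final value $\tilde u_{k+p}$.
- Otherwise put $u_k=\tilde u_k^\perp$ and, if $k<N'$, put $\tilde u_{k+1}=A_ku_k+g_{k+1}$.

Then
$$u_k=A_{k-1}u_{k-1}+g_k+a_k\tau_k,$$
where the scalars $a_k$ vanish at bound times.

The tangential errors do not affect normal components, and $A_k$ multiplies normal components by $\pm b/|A_k\tau_k|$. At a free return, (H2) therefore gives
$$|\tilde u_k^\perp|\le\sum_{j\le k}b^{k-j}|Df^{j-k}\tau_k|\le2 .$$
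So Lemma 6 does apply.

At the other free times $b/|A_k\tau_k|\le1/2$. Hence, after a bound period $[n,n+p]$ and up to the next free return,
$$|\tilde u_k|\le K+Ke^{3\kappa p}2^{-(k-n-p)}.$$
Up to the first free return, $|\tilde u_k|\le K$. Since $a_k\tau_k=u_k-\tilde u_k$, Lemma 6 gives
$$\|u\|_2+\|a\|_2\le KR_N,\qquad |u_k|+|a_k|\le K\max_{n\le k}\rho_n^{-1}.$$

*Step 2: removing the errors.* The sequence
$$v_k=u_k+\sum_{j>k}a_jDf^{k-j}(z_j)\tau_j$$
solves (2). For a free time $j$, (H2) gives $|Df^{k-j}\tau_j|\le Ke^{-c(j-k)}$ if $k$ is free or if $[k,j]$ contains a free return. By Young's inequality these terms have $\ell^2$ norm at most $K\|a\|_2$.

In the remaining terms $n<k<n+p\le j$, where $n$ is the last free return up to time $j$. There $|a_j|\le Ke^{3\kappa p}$, and by Lemma 6
$$|Df^{k-j}\tau_j|\le Ke^{\kappa p}e^{-c(j-n-p)} .$$
These terms sum, over this bound period, to at most $Kpe^{4\kappa p}\le K/\rho_n$. This proves the first estimate.

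By Lemma 5 and Borel–Cantelli, $\rho_n^{-1}\le C(z)(1+n)^2$ for almost every $z$. The same bounds then give the second estimate. ∎

By (H5), $B$ is, up to a null set, a countable union of sets on each of which $\pi(x)=f^jz(x)$, with $j$ fixed and $z(x)\in\gamma$. Lemmas 3 and 7 give, almost everywhere,
$$S_N(x)\le C(x)R_{N+j}(z(x))\qquad\text{for all }N. \tag{9}$$
By Lemmas 2 and 5, $R_N/N$ is tight for arclength, and hence for every absolutely continuous finite measure on $\gamma$. So $S_N/N$ is tight under $\nu$. Corollary 1 completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

The mechanism is the one suggested in [HYG1]. An orbit that passes within $\sqrt d$ of a critical point can be pushed beyond the tip of a fold. In the plane, we must also show that no other leaf of the attractor supplies a shadow.

### An obstruction to shadowing

Let $\zeta$ be the critical point of a free segment $\sigma$ that crosses the strip. For $k\in\mathbb Z$ put
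$$\zeta_k=f^k\zeta,\qquad e_k=Df^k(\zeta)\tau,\qquad \eta_k(u)=(-b)^{-k}\det(e_k,u),$$
with $\tau$ pointing to the right. Then $\eta_{k+1}\circ Df(\zeta_k)=\eta_k$. By (H2) and (8),
$$|\eta_k|\le b^{|k|}\quad(k\le0),\qquad |\eta_k|\le Ke^{2\kappa k}/W_k\quad(k\ge0). \tag{10}$$
Let $I=\lceil\log(1/d)\rceil$, and let $J$ be the first time with $W_J\ge d^{-4/5}$. By (7),
$$J=O(\log(1/d)),\qquad e^{4\kappa J}\le Kd^{-1/30},\qquad W_j\le5d^{-4/5}\quad(j\le J).$$

**Lemma 8.** *The following holds for small $d$, uniformly in $\zeta$. Let $(y_k)_{-I\le k\le J}$ be a $d$-pseudo-orbit with*
$$|y_k-\zeta_k|\le\sqrt d/10\quad(k\le0),\qquad \Xi:=\sum_{-I<k\le J}\eta_k(\xi_k)\ge d/2 .$$

1. *The pseudo-orbit is not $d^{1/4}$-shadowed.*
2. *There is no $j\in[1,J]$ and critical point $\zeta'$ of a free segment crossing the strip such that $|y_k-f^{k-j}\zeta'|\le\sqrt d$ for $-I\le k\le j$.*

*Proof.* Write an arbitrary $d$-pseudo-orbit as $\zeta_k+u_k$. Put $s_k=\eta_k(u_k)$, and let $u^X$ denote the abscissa of $u$. Since $f$ is quadratic,
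$$u_{k+1}=Df(\zeta_k)u_k+\xi_{k+1}-a(u_k^X)^2(1,0),$$
and therefore
$$s_{k+1}-s_k=\eta_{k+1}(\xi_{k+1})-a(u_k^X)^2\eta_{k+1}(1,0). \tag{11}$$
Write $u_0$ as $\alpha e_0$ plus a vertical vector. That vector has length at most $2|s_0|$. Put $\Delta=\alpha^2+d$.

*Step 1: the future.* Let $1\le j\le J$. Suppose that $|s_0|\le2\Delta$ and that $|u_k|\le d^{1/6}$ for $0\le k<j$. We claim that
$$|u_j-\alpha e_j|\le K\Delta W_j,\qquad s_j=s_0+\sum_{k=1}^j\eta_k(\xi_k)-q_j\alpha^2+o(\Delta), \tag{12}$$
where $3/2\le q_j\le5/2$.

Decomposing vectors in the basis $w_i,e_i$ and using (7) and (8) gives
$$\|Df^{k-i}(\zeta_i)\|\le Ke^{4\kappa i}W_k/W_i\qquad(0\le i\le k).$$
Put $\chi_k=|u_k-\alpha e_k|/W_k$. For $k<j$ we have $|u_k|^2\le2\alpha^2+Kd^{1/6}\chi_kW_k$. Variation of constants gives, for $k\le j$,
$$\chi_k\le K\Delta+K\sum_{i=1}^ke^{4\kappa i}\big(\Delta/W_i+d^{1/6}\chi_{i-1}\big)\le K\Delta+o(1)\max_{i<k}\chi_i .$$
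This proves the first part of (12).

Replacing $u_k$ by $\alpha e_k$ in the quadratic term of (11) now makes a total error of at most $K\Delta Je^{4\kappa J}d^{1/6}=o(\Delta)$. The resulting coefficient is
$$q_j=a\sum_{0\le k<j}(e_k^X)^2\eta_{k+1}(1,0).$$
Since $Df(0,1)=(1,0)$, the term $k=0$ equals $a(e_0^X)^3$, which is close to $2$. The other terms sum to at most $2\sum_{k\ge1}(C_0b)^{2k}C_0^{k+1}=O(b^2)$. This proves (12).

*Step 2: the given pseudo-orbit.* Summing (11) over the past and using (10) gives
$$\Big|s_0-\sum_{-I<k\le0}\eta_k(\xi_k)\Big|\le0.03\,d+o(d).$$
Also $q_j\alpha^2\le0.03\,d$. By induction on $j$, (12) applies up to time $J$ and gives $|y_j-\zeta_j|\le Kd^{1/5}$. The terms of $\Xi$ decay exponentially. So for some constant $j_0$,
$$s_j(y)\ge d/4\qquad(j_0\le j\le J). \tag{13}$$

*Step 3: true orbits.* Let $x$ be a true orbit with $|x_k-\zeta_k|\le2d^{1/4}$ for $-I\le k\le0$. Let $z\in\sigma$ have the same abscissa as $x_0$. Put $r=|x_0-z|$ and $v_k=x_k-f^kz$. By (H2) and $\|Df^{-1}\|\le5/b$,
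$$|v_{-k}|\le\min\big(5d^{1/4},\,(5/b)^kr\big)\qquad(0\le k\le I).$$
Identity (11) and the first bound in (10) also hold along the backward orbit of $z$. Hence
$$r/2\le b^I+2\sum_{k=1}^Ib^{k-1}|v_{-k}|^2\le b^I+Kr^{9/10}d^{11/40}\sum_{k\ge1}\big(5^{9/10}b^{1/10}\big)^k .$$
Since $b$ is small, the series converges and $b^I\le d^3$. It follows that $r\le d^2$.

The curvature of $\sigma$ is $O(b)$, so $|s_0|\le\alpha^2/2+d^2$. If in addition $|u_k|\le d^{1/6}$ for $0\le k<j$, then (12) applies with $\xi=0$ and gives
$$s_j(x)\le o(d). \tag{14}$$

*Proof of 1.* A $d^{1/4}$-shadow $x$ would satisfy (14) at $j=J$. With (13) and (10), this gives
$$d/5\le s_J(y)-s_J(x)\le|\eta_J|d^{1/4}\le Kd^{-1/60+4/5+1/4}=o(d),$$
a contradiction.

*Proof of 2.* Suppose that $j$ and $\zeta'$ exist. Put $\ell=\min(e^{cj}\sqrt d,\,d^{1/4})$, and take a point at distance $\ell$ from $\zeta'$ on its free segment. Let $x'$ and $x''$ be the true orbits through $\zeta'$ and through this point at time $j$. By (H2),
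$$|x'_k-x''_k|\le2\ell e^{-c(j-k)}\qquad(k\le j).$$
Both orbits therefore satisfy the hypotheses of Step 3, with $|\alpha|\le5\sqrt d$. By (12),
$$\ell\le10\sqrt d\,(C_0b)^j+KdW_j .$$
Since $\ell\ge\sqrt d$, this gives $W_j\ge\ell/(Kd)$. In particular $j\to\infty$ as $d\to0$. Now (13), (14) and (10) give
$$d/5\le s_j(y)-s_j(x')\le|\eta_j|\sqrt d\le Kd\,e^{2\kappa j}\max(e^{-cj},d^{1/4})=o(d),$$
again a contradiction. ∎

### Close returns occur often enough

**Lemma 9.** *For each $\ell>0$ there is $T_0$ with the following property. If $\omega\in\mathcal P_k$ has a free image of length at least $\ell$, then for some $n\in[k,k+T_0]$ it contains an element $\omega'\in\mathcal P_n$ whose image is free and crosses the strip. The free returns of $\omega'$ in $[k,n)$ have depth at most $T_0$.*

*Proof.* Measure free segments with the weight $\phi(X)|dX|$, where
$$\phi(X)=(1+\delta^2/100-X^2)^{-1/2}.$$
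Their weighted lengths are bounded. We have $\phi\ge0.99$, and $\phi$ is close to $1$ on the strip. Direct calculation gives
$$4|X|\,\phi(1-2X^2)\ge1.98\,\phi(X)\qquad(\delta/2\le|X|\le1).$$
Since $(a,b)$ is close to $(2,0)$, the map $f$ multiplies the weighted length of an outside piece by at least $1.9$.

Consider a free image of weighted length $L$ that does not cross the strip. It has at most one outside piece. If that piece has weighted length at least $0.6L$, follow it for one step. Its image is free, with weighted length at least $1.1L$.

Otherwise the inside pieces have total length at least $L/3$. Take the one farthest from the binding point. By (H4), its depth $\mu$ satisfies $e^{-\mu}\ge L/K_0$, and its length is at least $L/(K_0\mu^2)$, where $K_0$ is absolute. Its bound period multiplies its length by at least $e^{c\mu/4}$. Since $\mu\ge\log(1/\delta)-1$ is large, we again obtain a free image of weighted length at least $1.1L$.

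The duration and depth of each stage are bounded in terms of $\ell$. So is the number of stages before the strip is crossed. ∎

Fix $\varepsilon\in(0,1)$. Let $H_n$ be the set of $z\in\gamma$ such that the element of $\mathcal P_n$ containing $z$ has a free image crossing the strip, and
$$\rho_n(z)\le\varepsilon\sqrt d,\qquad R_n(z)\le\varepsilon/\sqrt d .$$
The sets $H_n$ are pairwise disjoint, because $z\in H_n$ implies $R_{n+1}(z)\ge1/(\varepsilon\sqrt d)$.

**Lemma 10.** *Let $E\subset\gamma$ have positive length. For every sufficiently small $t>0$, with $N=\lfloor t/(2\sqrt d)\rfloor$,*
$$\liminf_{d\to0}\Big|E\cap\bigcup_{N/2\le n\le N}H_n\Big|>0 .$$

*Proof.* By (H1) and Lemma 5, the points that are bound throughout $[k,k+T_1]$ have total length at most $Ke^{-T_1/5}$. Use also the last part of Lemma 5 to choose $T_1$ and $\ell$, depending only on $|E|$, with the following property. For each $k$, outside a set of length $|E|/10$, the first free time $k'\ge k$ is at most $k+T_1$, and the element of $\mathcal P_{k'}$ containing the point has an image of length at least $\ell$. Put $T=T_1+T_0(\ell)$.

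Let $K_1$ be the constant in (H4). By Lemma 2, for small $t$ we have $R_N\le\varepsilon/(2K_1\sqrt d)$ outside a set of length $|E|/10$.

Let $E'$ be a finite union of arcs with $|E\triangle E'|\le|E|/10$. Fix $k\in[N/2,N-T]$. Consider the elements $\omega\in\mathcal P_{k'}$ that lie in $E'$ and contain a point outside both exceptional sets. They are disjoint, and each has length at most $Ke^{-ck}$. So for small $d$ their total length is at least $|E|/2$.

Apply Lemma 9 to each such $\omega$. On the resulting $\omega'$,
$$R_n\le\frac{\varepsilon}{2\sqrt d}+O(1)\le\frac{\varepsilon}{\sqrt d}.$$
By distortion, $|Df^n\tau|\le K5^T/|\omega|$ on $\omega$. So the part of $\omega'$ where $\rho_n\le\varepsilon\sqrt d$ has length at least $\varepsilon\sqrt d\,|\omega|/(K5^T)$. Hence
$$\sum_{n=k}^{k+T}|E'\cap H_n|\ge\frac{\varepsilon\sqrt d\,|E|}{K5^T}.$$
Summing over $k$ gives $|E'\cap\bigcup H_n|\ge c_1\varepsilon t$ for small $d$, where $c_1>0$ does not depend on $E'$. Finally, choose $E'$ so that also $|E\triangle E'|\le c_1\varepsilon t/2$. ∎

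### End of the proof

Choose $B_0\subset B$ with $\nu(B_0)>0$ on which the integer $j$ in (9) is constant, $C(x)\le C_1$, and the convergence in (H5) is uniformly exponential. A fixed shift of time changes nothing below, so we take $j=0$.

Let $E\subset\gamma$ be a set of positive length on which the density of $\pi_*(\nu|_{B_0})$ is bounded below. Fix $\varepsilon$ with $(2C_1+2)\varepsilon\le1/20$.

An extension of an unshadowable pseudo-orbit is unshadowable. So it suffices to take $t$ small and $N$ as in Lemma 10, and to consider pseudo-orbits of length $2N$.

For $N/2\le n\le N$ put $A_n=B_0\cap\pi^{-1}H_n$. These sets are disjoint. By Lemma 10, their union has $\nu$-measure at least some $c_2>0$ for all small $d$.

A point $x\in A_n$ determines a critical point $\zeta$, namely the binding point of $f^n\pi(x)$. Moving the origin of time to $n$, it also determines the sum $\Xi$ of Lemma 8. Let
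$$A_n^\xi=\{x\in A_n:\Xi\ge d/2\}.$$
For fixed $x$, the terms of $\Xi$ are independent and symmetric. Since $|\eta_0|=1$, one of them is a coordinate of a uniform point in the disc of radius $d$. That term exceeds $d/2$ with probability greater than $1/6$. So $\mathbb P(\Xi\ge d/2)\ge1/12$, and
$$\mathbb E\,\nu\Big(\bigcup_nA_n^\xi\Big)\ge c_2/12. \tag{15}$$

Now fix $\xi$, and let $h_n$ be the map of Theorem C for the first $n$ steps. On $A_n$ we have $S_n\le C_1\varepsilon/\sqrt d$, by (9). Since $M\le4$, the map $h_n$ is defined there, with Jacobian between $e^{-1}$ and $e$.

Let $y$ be the pseudo-orbit starting at $h_n(x)$, where $x\in A_n^\xi$. Theorem C, (H5) and (H2) give, for $N/4\le k\le n$,
$$|y_k-f^{k-n}\zeta|\le2C_1\varepsilon\sqrt d+o(\sqrt d)+2\varepsilon\sqrt d\le\sqrt d/10. \tag{16}$$
By part 1 of Lemma 8, $y$ is not $d^{1/4}$-shadowed on $[0,2N]$.

The sets $h_n(A_n^\xi)$ are pairwise disjoint. Indeed, suppose that $y_0$ belongs to the sets with indices $n<n'$. Apply Lemma 8 at time $n$. Then (16) for $n'$ contradicts part 2 if $n'-n\le J$, and part 1 if $n'-n>J$.

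The maps $h_n$ thus combine into one injective map on $\bigcup_n A_n^\xi$. By (4) and (15), the probability that the pseudo-orbit is not $d^{1/4}$-shadowed is at least $c_2/(12e)-o(1)$. This proves the first part of Theorem B.

For the second part, take a critical point $\zeta$ as in Lemma 8; one exists by Lemma 9. Put $y_k=\zeta_k$ for $k<0$, let $\xi_0=(0,d)$, and let all other errors vanish. Then $\Xi=e_0^Xd\ge d/2$. By Lemma 8, this pseudo-orbit of length $I+J=O(\log(1/d))$ is not $d^{1/4}$-shadowed. ∎
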